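# Asymptotically good codes with good Schur powers over every finite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Randriambololona constructed asymptotically good binary codes whose squares under coordinatewise multiplication are also asymptotically good, and asked whether the same is possible for cubes and higher powers. We show that it is possible for every power and over every finite field. We also determine exactly how large the relative distance of the $t$-th power can be at positive rate. For binary codes the threshold is $2^{-t}$. The codes are given by a closed formula. Their rate comes from an identity for reciprocals of torsion points of a Drinfeld module, which resembles the colour-class identity behind the face codes of Chen, Lü and Yu.

## 1. Introduction

For a linear code $C\subseteq\mathbb F_q^N$, let $R(C)=\dim C/N$ be its rate and $\delta(C)$ its minimum distance divided by $N$. The *Schur power* $C^{*t}$ is the span of all coordinatewise products of $t$ codewords. A sequence of codes with lengths tending to infinity is *asymptotically good* if $R$ and $\delta$ are bounded away from zero.

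Taking $t$-th powers of a systematic basis shows that $\dim C^{*t}\ge\dim C$. So the difficulty in making both $C$ and $C^{*t}$ good is to keep $R(C)$ and $\delta(C^{*t})$ positive together. Random codes do not help, since their squares typically fill the whole space [CCMZ].

Following [R1], let $\tau(q)$ be the supremum of the $t$ for which there are asymptotically good $q$-ary codes whose $t$-th powers are asymptotically good. Let $\delta_q(t)$ be the supremum of $\liminf\delta(C_n^{*t})$ over all sequences of $q$-ary codes with lengths tending to infinity and $\liminf R(C_n)>0$.

### Previous results

Algebraic geometry codes give $\delta_q(t)\ge 1-t/A(q)$, where $A(q)$ is Ihara's constant; see [R1], and [CCX] for versions with good duals. The Drinfeld–Vlăduţ bound says that $A(q)\le\sqrt q-1$ [DV]. This method therefore requires $t<\sqrt q-1$, and it gives nothing for cubes when $q\le16$.

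Answering a question of Zémor, Randriambololona [R1] proved in 2012 that $\tau(q)\ge2$ for every $q$. His binary codes give $\delta_2(2)\ge0.0035$. He left open the case of cubes and higher powers, singling out $q=2$, and asked whether $\tau(2)$ is finite. See also the survey [R2]. To my knowledge, the best general bound has remained
$$\tau(q)\ge\max\{2,\lceil A(q)\rceil-1\}.$$

Recent work on transversal quantum gates [SJ, LWC] constructs good binary codes with $C^{*t}\subseteq C^\perp$. That orthogonality condition does not give $C^{*t}$ linear minimum distance.

### New results

Write $t-1=\alpha(q-1)+\beta$ with integers $\alpha\ge0$ and $0\le\beta<q-1$, and put
$$\theta_q(t)=\Big(1-\frac1q\Big)\Big(1-\frac\beta q\Big)q^{-\alpha}.$$
In particular $\theta_2(t)=2^{-t}$.

**Theorem 1.** Let $q$ be a prime power, $t\ge1$ an integer, and $0<\varepsilon<1$. There is an explicit sequence of $q$-ary linear codes $C_n$, whose lengths form an increasing geometric progression, such that
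$$R(C_n)\ge\Big(\frac{\varepsilon}{q^{4t+1}}\Big)^{6t^2}\qquad\text{and}\qquad \delta(C_n^{*j})\ge(1-\varepsilon)\,\theta_q(j)\quad\text{for all }1\le j\le t.$$
Each $C_n$ has a transitive group of coordinate permutations. For fixed $q,t,\varepsilon$, a generator matrix can be computed in deterministic time polynomial in the length.

The distances are optimal, by the following bound of Plotkin type.

**Theorem 2.** Every $q$-ary linear code $C$ of dimension $k\ge1$ satisfies
$$\delta(C^{*t})\le\theta_q(t)+\frac1{\theta_q(t)\sqrt k}.$$

**Corollary 3.** For every prime power $q$ and every $t\ge1$,
$$\tau(q)=\infty\qquad\text{and}\qquad\delta_q(t)=\theta_q(t).$$

Even for binary squares, this replaces the lower bound $0.0035$ by the exact value $1/4$.

The main step is the following theorem. For fixed $m\ge3$ and large $\ell$, it gives good powers over $\mathbb F_Q$ up to order about $Q^{1-1/m}/m$, well beyond $\sqrt Q$.

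**Theorem 4.** Let $\ell$ be a prime power, $m\ge2$, $n\ge1$ and $Q=\ell^m$. There is an explicit $\mathbb F_Q$-linear code $V$, of length $|\mathrm{SL}_m(\mathbb F_\ell[T]/(T^n))|$ and rate at least $\ell^{-m^2}$, with the following property. If a nonzero word is a polynomial of total degree at most $d$ in codewords of $V$, then the fraction of its coordinates that vanish is at most
$$\frac{md}{\ell^{m-1}-1}.$$

### The method and related work

Chen, Lü and Yu [CLY, §§4–5] study simple $m$-polytopes whose facets are properly coloured with $m$ colours. Each facet $F$ has an indicator function $\xi_F$ on the vertices, and for each colour $i$,
$$\sum_{F\text{ of colour }i}\xi_F=1.$$
This identity makes their face codes into a chain of Schur powers $\mathfrak B_0\subset\mathfrak B_1\subset\dots\subset\mathfrak B_m$. The chain reaches the whole space after $m$ steps, however many vertices there are.

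Large dimension in bounded degree is what we need. Indicator functions of one colour have disjoint supports, so they cannot be both numerous and of large weight. We use an identity of the same form for nowhere vanishing functions. In the presence of a $p$-group symmetry, this identity forces the $m$-fold products to span everything (Section 2). Reciprocals of roots of additive polynomials satisfy the identity (Section 3), and they extend to algebraic functions with very few poles (Section 4). The Riemann–Roch theorem is never used, so the Drinfeld–Vlăduţ bound is no obstacle.

The Drinfeld module in Section 4 belongs to the family underlying the towers of Bassa, Beelen, Garcia and Stichtenoth [BBGS]. Reciprocals of its torsion points are the familiar Eisenstein series of weight one. Evaluation at supersingular points goes back to Ihara and to Tsfasman, Vlăduţ and Zink. The descent to $\mathbb F_q$ in Section 5 extends Randriambololona's use of Frobenius-twisted products [R1].

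Apart from textbook algebra, the proofs use one outside result, the minimum distance of projective Reed–Muller codes.

**Fact 5** (Sørensen [So]; see [GL] for a complete proof). Let $1\le j\le(M-1)(q-1)$. A homogeneous polynomial of degree $j$ over $\mathbb F_q$ that does not vanish on all of $\mathbb F_q^M$ is nonzero at no fewer than $\theta_q(j)\,q^M$ points of $\mathbb F_q^M$.

Throughout, $p$ is the characteristic and $\Omega$ is an algebraic closure of $\mathbb F_p$.

## 2. Coloured partitions of unity

**Lemma 6.** Let a finite $p$-group $U$ act on finite sets $Y_1,\dots,Y_m$, and suppose that the diagonal action on $Y_1\times\dots\times Y_m$ is free. Suppose we have functions $\xi_y:U\to\Omega$, indexed by $y\in Y_1\sqcup\dots\sqcup Y_m$, such that
$$\xi_y(gh)=\xi_{hy}(g)\quad(g,h\in U),\qquad\qquad\sum_{y\in Y_i}\xi_y=1\quad(1\le i\le m).$$
Then the products $\xi_{y_1}\cdots\xi_{y_m}$ with $y_i\in Y_i$ span the space $\Omega^U$ of all functions on $U$.

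*Proof.* Let $\mathfrak B$ be their span. Let $\Phi\in\mathfrak B$ be the sum of the products over a set of representatives of the $U$-orbits on $Y_1\times\dots\times Y_m$. Since the action is free,
$$\sum_{h\in U}\Phi(h)=\sum_{(y_1,\dots,y_m)}\ \prod_{i=1}^m\xi_{y_i}(1)=\prod_{i=1}^m\ \sum_{y\in Y_i}\xi_y(1)=1.$$

The space $\mathfrak B$ is stable under right translation, and hence so is its orthogonal complement $\mathfrak B^\perp$ for the standard bilinear form. A nonzero representation of a finite $p$-group in characteristic $p$ has a nonzero fixed vector. So if $\mathfrak B^\perp\neq0$, it contains the constant function $1$. This contradicts $\sum_h\Phi(h)=1$. ∎

## 3. The code $V$ and its rate

Fix $\ell,m,n$ and $Q=\ell^m$ as in Theorem 4, and put $A=\mathbb F_\ell[T]/(T^n)$. We use two elementary facts about finite $A$-modules.

- **(A1)** A module with $\ell^{rn}$ elements in which $\ker T$ has $\ell^r$ elements is free of rank $r$. Indeed, it is a sum of $r$ cyclic modules, each of size at most $\ell^n$.
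- **(A2)** A free submodule of a free module is a direct summand. Indeed, multiplying by $T^{n-1}$ shows that its basis remains independent modulo $T$.

Powers of the polynomials $\phi_0,\phi,\psi$ below denote iterates under composition. Let
$$\phi_0(X)=X-X^Q,\qquad W=\{y\in\Omega:\phi_0^n(y)=0\}.$$
The polynomial $\phi_0^n$ is $\mathbb F_\ell$-linear and separable of degree $Q^n$. Let $T$ act on $W$ as $\phi_0$. By (A1), $W$ is a free $A$-module of rank $m$.

Let $n'$ be the least power of $p$ with $n'\ge n$. Then $\phi_0^{n'}(X)=X-X^{Q^{n'}}$, so $W$ lies in the finite field $F=\mathbb F_{Q^{n'}}$. When $n$ is a power of $p$, we simply have $W=F$.

Let $G=\mathrm{SL}_A(W)\cong\mathrm{SL}_m(A)$. For $\mathbf y=(y_1,\dots,y_m)\in(W\setminus0)^m$, define $f_{\mathbf y}:G\to F$ by
$$f_{\mathbf y}(g)=\frac1{g(y_1)\,g(y_2)\cdots g(y_m)},$$
where the product and the inverse are taken in the field $F$. Let $V_F$ be the $F$-span of these functions, and put
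$$V=\{\mathrm{Tr}_{F/\mathbb F_Q}\circ f:\ f\in V_F\}\subseteq\mathbb F_Q^{\,G}.$$

**Proposition 7.** We have $V\subseteq V_F$ and $\dim_{\mathbb F_Q}V\ge\ell^{-m^2}|G|$.

*Proof.* On $W$, the map $y\mapsto y^Q$ is multiplication by $1-T$, so it commutes with $G$. Hence $f_{\mathbf y}^{\,Q}=f_{(y_1^Q,\dots,y_m^Q)}$. Thus $V_F$ is stable under coordinatewise $Q$-th powers, and $V\subseteq V_F$.

If $(\lambda_i)$ and $(\lambda_i^*)$ are trace-dual bases of $F/\mathbb F_Q$, then $f=\sum_i\lambda_i^*\,\mathrm{Tr}_{F/\mathbb F_Q}(\lambda_if)$. So $V$ spans $V_F$ over $F$, and it suffices to bound $\dim_FV_F$ from below.

Let $U\subseteq G$ be the kernel of the action on $W/TW$. It is a $p$-group of index at most $\ell^{m^2}$. Choose an $A$-basis $x_1,\dots,x_m$ of $W$, and put
$$Y_i=x_i+TW,\qquad u_i=T^{n-1}x_i\ne0.$$
The group $U$ preserves each $Y_i$. It acts freely on $\prod_iY_i$, because every tuple in this product is an $A$-basis of $W$.

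The set $Y_i$ is the set of roots of the separable polynomial $\phi_0^{n-1}(X)-u_i$. This polynomial has constant term $-u_i$ and linear coefficient $1$. Therefore
$$\sum_{y\in Y_i}\frac1y=\frac1{u_i}.$$
Consequently the functions
$$\xi_y(g)=\frac{u_i}{g(y)}\qquad(y\in Y_i,\ g\in U)$$
satisfy the hypotheses of Lemma 6. The restrictions of the $f_{\mathbf y}$ to $U$ therefore span $\Omega^U$. The rank of a matrix does not depend on the field containing its entries, so $\dim_FV_F\ge|U|\ge\ell^{-m^2}|G|$. ∎

## 4. Counting zeros

Put $b=\ell^{m-1}$.

**Proposition 8.** Let $f:G\to\Omega$ be a polynomial over $\Omega$, of total degree at most $D$, in the functions $g\mapsto1/g(y)$ for $y\in W\setminus0$. If $f$ is not identically zero, then it has at most $D|G|/(b-1)$ zeros.

By Proposition 7, every word of $V$ is such a polynomial of degree at most $m$. So Propositions 7 and 8 together prove Theorem 4.

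### 4.1. A deformation of $W$

Let $z$ be an indeterminate, let $K=\Omega(z)$, and put
$$\phi(X)=X+zX^{b}-X^{Q}.$$
The polynomial $\phi^n$ has degree $Q^n$, has linear coefficient $1$, and reduces to $\phi_0^n$ modulo $z$. By Hensel's lemma, each $y\in W$ lifts to a unique root $\tilde y\in\Omega[[z]]$ of $\phi^n$. These lifts form the full set $\widetilde W$ of roots.

Let $T$ act on $\widetilde W$ as $\phi$. Reduction modulo $z$ is then an isomorphism of $A$-modules $\widetilde W\to W$. The field $E=K(\widetilde W)$ is Galois over $K$, and its Galois group $\Gamma$ acts faithfully and $A$-linearly on $\widetilde W$.

We also need the behaviour at $z=\infty$. Embed $K$ in $L=\Omega((\pi))$ by $z\mapsto\pi^{-(b-1)}$, and extend this to an embedding of $E$ in an algebraic closure $\overline L$. Let $v$ be the valuation on $\overline L$ with $v(\pi)=1$. Put
$$\psi(Z)=\pi^{-1}\phi(\pi Z)=Z+Z^b-\pi^{Q-1}Z^Q.$$
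If $\zeta\ne0$ and $v(\zeta)>0$, then $v(\psi(\zeta))=v(\zeta)$, so no iterate of $\psi$ vanishes at $\zeta$. Hence
$$v(\tilde y)\le1\qquad\text{for all }y\in W\setminus0.\tag{1}$$

### 4.2. The Galois group

For $n=1$, Galois groups of such trinomials were studied by Abhyankar [Ab], and general open image theorems are due to Pink [Pi]. We need the exact group and give a direct proof. Step 1 is the usual construction of the Weil pairing for Drinfeld modules; compare [vdH].

**Lemma 9.** $\Gamma=\mathrm{SL}_A(\widetilde W)$.

*Proof.* **Step 1: every element of $\Gamma$ has determinant $1$.** For $w\in\widetilde W$, put
$$\omega(w)=\sum_{i=0}^{n-1}\phi^{\,n-1-i}(w)\,T^i\ \in E[T]/(T^n).$$
Then $\omega(\phi(w))=T\omega(w)$, so $\omega$ is $A$-linear. Let $\rho$ be the ring endomorphism of $E[T]/(T^n)$ that raises each coefficient to the $\ell$-th power. Applying $\phi$ to each coefficient of $\omega(w)$ gives $T\omega(w)$. In other words,
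$$\rho^m\omega(w)=(1-T)\,\omega(w)+z\,\rho^{m-1}\omega(w).\tag{2}$$

Take an $A$-basis $w_1,\dots,w_m$ of $\widetilde W$, and let
$$\Delta=\det\big(\rho^{\,j-1}\omega(w_i)\big)_{1\le i,j\le m}=\sum_{i=0}^{n-1}\Delta_iT^i.$$
By (2), $\rho\Delta=(-1)^{m-1}(1-T)\Delta$. So $\Delta_i^\ell=(-1)^{m-1}(\Delta_i-\Delta_{i-1})$, where $\Delta_{-1}=0$. By induction, all $\Delta_i$ lie in $\Omega$. Thus $\Gamma$, acting on coefficients, fixes $\Delta$.

The coefficient $\Delta_0$ is the Moore determinant of the $\mathbb F_\ell$-independent elements $\phi^{n-1}(w_i)$. It is nonzero, so $\Delta$ is a unit. For $\sigma\in\Gamma$ we have $\sigma\omega(w)=\omega(\sigma w)$, and hence $\sigma\Delta=\det(\sigma)\Delta$. Therefore $\det(\sigma)=1$.

**Step 2: $\Gamma$ contains all transvections fixing one hyperplane.** Work in $\overline L$, and let $S=\widetilde W\cap\pi\Omega[[\pi]]$. This is an $A$-submodule of $\widetilde W$.

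Modulo $\pi$, the polynomial $\psi^i$ is separable of degree $b^i$. By Hensel's lemma it has exactly $b^i$ roots in $\Omega[[\pi]]$. Using $i=1$ and $i=n$ in (A1), we see that $S$ is free of rank $m-1$. By (A2), $S$ is the kernel of a surjective linear form $\mu:\widetilde W\to A$.

The group $J=\mathrm{Gal}(LE/L)$ is a subgroup of $\Gamma$ and fixes $S$ pointwise. By Step 1,
$$J\subseteq\{\,w\mapsto w+\mu(w)s\ :\ s\in S\,\}.\tag{3}$$
The right side has $b^n$ elements. We show that $|J|\ge b^n$.

The Newton polygon of $\psi$ gives a root $\zeta_1$ of $\psi$ with $v(\zeta_1)=-c$, where
$$c=\frac{Q-1}{Q-b}=\frac{Q-1}{(\ell-1)b}.$$
Suppose $v(\zeta_i)=-c_i$ with $0<c_i\le c$. The Newton polygon of $\psi(Z)-\zeta_i$ has vertices $(0,-c_i)$, $(b,0)$ and $(Q,Q-1)$. So this polynomial has a root $\zeta_{i+1}$ of valuation $-c_i/b$. By induction we obtain $\pi\zeta_n\in\widetilde W$ with
$$v(\zeta_n)=-\frac{(Q-1)/(\ell-1)}{b^n}.$$
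The numerator is an integer prime to $p$. So the ramification index of $LE/L$ is divisible by $b^n$, and (3) is an equality.

**Step 3: conjugation.** The polynomial $\phi(X)/X=1+zX^{b-1}-X^{Q-1}$ has degree one in $z$, with coprime coefficients in $\Omega[X]$. By Gauss's lemma it is irreducible over $K$. So $\Gamma$ is transitive on the nonzero elements of $\ker\phi\cong\widetilde W/T\widetilde W$.

Reduce the forms $\mu\circ\sigma$, $\sigma\in\Gamma$, modulo $T$. Their common kernel is a proper $\Gamma$-stable subspace of $\widetilde W/T\widetilde W$, so it is zero. Hence some $m$ of these forms, say $\mu_i=\mu\circ\sigma_i$, are a system of $A$-linear coordinates on $\widetilde W$.

The group $\sigma_i^{-1}J\sigma_i$ consists of all maps $w\mapsto w+\mu_i(w)s$ with $\mu_i(s)=0$. Thus, in these coordinates, $\Gamma$ contains all elementary matrices. They generate $\mathrm{SL}_m(A)$ because $A$ is a local ring. ∎

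### 4.3. Proof of Proposition 8

By Lemma 9, $\Gamma=\{\sigma_g:g\in G\}$, where $\sigma_g(\tilde y)=\widetilde{g(y)}$. Write $f(g)=P\big((1/g(y))_{y\ne0}\big)$ with $\deg P\le D$, and put
$$\tilde f=P\big((1/\tilde y)_{y\neq0}\big)\in E.$$
Then $\sigma_g\tilde f$ lies in $\Omega[[z]]$ and has constant term $f(g)$. In particular $\tilde f\ne0$. Consider its norm
$$\nu=\prod_{g\in G}\sigma_g\tilde f\ \in K^\times.$$

The polynomial $\phi^n(X)/X\in\Omega[z][X]$ has constant term $1$, so every $1/\tilde y$ is integral over $\Omega[z]$. Hence $\nu\in\Omega[z]$. Each zero of $f$ contributes a factor divisible by $z$, so $f$ has at most $\deg\nu$ zeros.

By (1), $v(\sigma_g\tilde f)\ge-D$ for every $g$. Therefore
$$-(b-1)\deg\nu=v(\nu)\ge-D|G|.$$
This proves Proposition 8, and with it Theorem 4. ∎

## 5. Proof of Theorem 1

### 5.1. The codes

Put
$$e=4t+\lceil\log_q(1/\varepsilon)\rceil,\qquad\ell=q^e,\qquad m=2t,\qquad M=em,\qquad Q=\ell^m=q^M.$$
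Then $q^{4t}/\varepsilon\le\ell\le q^{4t+1}/\varepsilon$. For $n\ge1$, take $W,F,G,V$ from Section 3. Write $\mathrm{Tr}$ for the trace from $\mathbb F_Q$ to $\mathbb F_q$.

The code $C_n$ has coordinate set $G\times\mathbb F_Q^\times$ and consists of the words
$$(g,a)\longmapsto\mathrm{Tr}\big(af(g)\big),\qquad f\in V.$$
Equivalently, $C_n$ is spanned by the words
$$(g,a)\longmapsto\mathrm{Tr}_{F/\mathbb F_q}\!\left(\frac{a\lambda}{g(y_1)\cdots g(y_{m})}\right),\qquad\lambda\in F,\quad y_1,\dots,y_m\in W\setminus0.\tag{4}$$

Its length is
$$N=(Q-1)|G|=(Q-1)\,|\mathrm{SL}_m(\mathbb F_\ell)|\,\ell^{(m^2-1)(n-1)}.$$
The map $V\to C_n$ is injective, so Proposition 7 gives
$$R(C_n)\ge\ell^{-m^2-m}\ge\ell^{-6t^2}\ge(\varepsilon/q^{4t+1})^{6t^2}.$$

Right translations of the group $G\times\mathbb F_Q^\times$ permute the words (4), so $C_n$ is transitive. Both $|F|\le Q^{pn}$ and $|W|^m=Q^{mn}$ are polynomial in $N$. We can therefore list the words (4) and extract a basis in polynomial time.

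It remains to bound the distance of $C_n^{*j}$. Fix $1\le j\le t$, and put
$$d=t\,q^{2t}\ell^{m-2}.$$
Since $2t\le q^t$,
$$\frac{md}{\ell^{m-1}-1}\le\frac{2t^2q^{2t}}{\ell-1}\le\frac{4t^2q^{2t}}{\ell}\le\frac{q^{4t}}\ell\le\varepsilon.\tag{5}$$
In particular $d<Q-1$.

### 5.2. Frobenius twists

For $I=(i_1,\dots,i_j)\in\{0,\dots,M-1\}^j$, write $\|I\|=q^{i_1}+\dots+q^{i_j}$. Because of carries, different multisets of exponents can give the same value modulo $Q-1$. The next lemma bounds all of them after a single Frobenius twist.

**Lemma 10.** For every $I\in\{0,\dots,M-1\}^j$ there is an $r\ge0$ with the following property. Every $I'\in\{0,\dots,M-1\}^j$ with $\|I'\|\equiv q^r\|I\|\pmod{Q-1}$ satisfies $\|I'\|\le d$.

*Proof.* The entries of $I$ cut the cycle $\mathbb Z/M$ into at most $t$ arcs. One arc has length at least $M/t=2e$. So after adding a suitable $r$ to all entries modulo $M$, they lie in
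$$[2t,\ 2t+M-2e]\subseteq[0,M-1].$$
Let $s$ be the value of $\|\cdot\|$ on the shifted tuple. Then
$$s\equiv q^r\|I\|\pmod{Q-1},\qquad q^{2t}\mid s,\qquad0<s\le d<Q-1.$$

Suppose $\|I'\|\equiv s\pmod{Q-1}$. Since $0<\|I'\|\le t(Q-1)$, we have $\|I'\|=s+\kappa(Q-1)$ with $0\le\kappa<t$. Assume $\kappa\ge1$, and consider
$$x=\|I'\|+\kappa-1=s+\kappa Q-1.$$
We have $x\equiv-1\pmod{q^{2t}}$, so the base-$q$ digit sum of $x$ is at least $2t$. But $x$ is a sum of $j+\kappa-1<2t$ powers of $q$, and digit sums are subadditive. This contradiction shows that $\kappa=0$, so $\|I'\|=s\le d$. ∎

### 5.3. The distance

Let $w$ be a nonzero word of $C_n^{*j}$. It is a finite sum
$$w(g,a)=\sum_{k}\prod_{u=1}^j\mathrm{Tr}\big(af_{k,u}(g)\big),\qquad f_{k,u}\in V.\tag{6}$$
Expanding the traces gives
$$w(g,a)=\sum_{s\in\mathbb Z/(Q-1)}w_s(g)\,a^s,\qquad\text{where}\quad w_s=\sum_{I:\ \|I\|\equiv s}\ \sum_k\ \prod_{u=1}^jf_{k,u}^{\,q^{i_u}}.$$
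The characters $a\mapsto a^s$ of $\mathbb F_Q^\times$ are linearly independent. Since $w^q=w$, it follows that $w_{qs}=w_s^{\,q}$.

As $w\ne0$, some function $w_s$ is nonzero, and then $s\equiv\|I\|$ for some $I$. Take $r$ from Lemma 10. The function $w_{q^rs}=w_s^{\,q^r}$ is nonzero, and it is a polynomial of degree at most $d$ in words of $V$. By Theorem 4 and (5), it is nonzero at no fewer than $(1-\varepsilon)|G|$ elements $g$.

For each such $g$, the function $a\mapsto w(g,a)$ is nonzero. By (6), it is given by a homogeneous polynomial of degree $j$ on the $\mathbb F_q$-vector space $\mathbb F_Q\cong\mathbb F_q^M$. By Fact 5, it is nonzero at no fewer than $\theta_q(j)Q$ points, all of which lie in $\mathbb F_Q^\times$. The weight of $w$ is therefore at least
$$(1-\varepsilon)|G|\cdot\theta_q(j)\,Q\ \ge\ (1-\varepsilon)\,\theta_q(j)\,N.$$
This proves Theorem 1. ∎

## 6. Proof of Theorem 2

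Let $C$ have length $N$ and dimension $k$, and write $\theta=\theta_q(t)$.

Regard the coordinates as linear forms on the code, and group the nonzero ones into proportionality classes. If some class has more than $N/k$ members, pass to the subcode of codimension one on which that class vanishes, and repeat. Each step creates more than $N/k$ new zero coordinates, so there are fewer than $k$ steps. We end with a nonzero subcode $C'$ in which every class has at most $N/k$ members. Let $\gamma N$ be the size of its support.

If $\theta\gamma\le1/\sqrt k$, the $t$-th power of any nonzero word of $C'$ is nonzero and has weight at most $\gamma N\le N/(\theta\sqrt k)$. So assume $\theta\gamma>1/\sqrt k$.

Recall that $t-1=\alpha(q-1)+\beta$. Choose distinct $\lambda_1,\dots,\lambda_\beta\in\mathbb F_q$, and put
$$P=X_0\prod_{i=1}^{\alpha}\big(X_0^{q-1}-X_i^{q-1}\big)\prod_{i=1}^{\beta}\big(X_{\alpha+1}-\lambda_iX_0\big).$$
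This polynomial is homogeneous of degree $t$. It is nonzero exactly when $X_0\neq0$, $X_1=\dots=X_\alpha=0$ and $X_{\alpha+1}/X_0\notin\{\lambda_1,\dots,\lambda_\beta\}$. These points form a fraction $\theta$ of $\mathbb F_q^{\alpha+2}$.

Choose $c_0,\dots,c_{\alpha+1}\in C'$ independently and uniformly. Let $H$ be the weight of the word $P(c_0,\dots,c_{\alpha+1})\in C^{*t}$. Its mean is $\theta\gamma N$. The values of this word at two coordinates in different classes are independent, so the variance of $H$ is at most $N^2/k$. Some outcome therefore satisfies $|H-\theta\gamma N|\le N/\sqrt k$. For that outcome,
$$0<H\le\Big(\theta+\frac1{\sqrt k}\Big)N,$$
which proves the theorem. ∎

Corollary 3 follows. Theorem 1 gives $\tau(q)=\infty$ and, letting $\varepsilon\to0$, gives $\delta_q(t)\ge\theta_q(t)$. Theorem 2 gives the reverse inequality.

## 7. What is not proved

The rate in Theorem 1 is small and has not been optimized. For binary squares of relative distance below $0.0035$, the rates in [R1] are better. Also, the codes $C_n$ are concatenated, so their dual distance is bounded. We do not settle whether $C$, $C^{*t}$ and $C^\perp$ can all be asymptotically good over $\mathbb F_2$ for $t\ge2$.
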